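\documentclass[12pt,a4paper]{article}
\usepackage{amsthm,amssymb,amsmath,enumerate}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Example}[Th]{Example}

\newcommand{\MC}{\mathbb{C}}
\newcommand{\MP}{\mathbb{P}}
\newcommand{\MQ}{\mathbb{Q}}
\newcommand{\MZ}{\mathbb{Z}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ON}{\operatorname}
\newcommand{\Pic}{\ON{Pic}}
\newcommand{\Cl}{\ON{Cl}}
\newcommand{\Br}{\ON{Br}}
\newcommand{\Sym}{\ON{Sym}}
\newcommand{\mult}{\ON{mult}}

\title{Conjugacy classes of the Klein simple group in the Cremona group of rank three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify, up to conjugation, the subgroups of the complex Cremona group of rank three which are isomorphic to $\ON{PSL}_2(7)$. Exactly four classes come from equivariantly birationally rigid Fano threefolds. One of these is new: it is a non-Gorenstein sextic with $49$ nodes. All other classes preserve a conic bundle, and they are parametrized by the $2$-torsion of two relative Brauer groups.
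\end{abstract}

\section{Introduction}
A conjugacy class of finite subgroups of the Cremona group $\ON{Cr}_n=\ON{Bir}(\MP^n_{\MC})$ is a birational class of actions on rational $n$-folds. To list these classes one has to find the equivariant Mori fiber spaces, to decide which of them are rational, and to determine the maps between them. We do this for $n=3$ and the Klein group $G=\ON{PSL}_2(7)$.

The group $G$ acts on $\MP^2$ with the invariants
\begin{align*}
f=x_0^3x_1+x_1^3x_2+x_2^3x_0,\qquad h=x_0x_1^5+x_1x_2^5+x_2x_0^5-5x_0^2x_1^2x_2^2 .
\end{align*}
In equations involving $f$ and $h$ it acts trivially on all other variables. Let $S_2$ be the del Pezzo surface $w^2=f$ and let $\iota$ be its Geiser involution. For $S=\MP^2$ or $S_2$ set
\begin{align*}
B(S)=\ker\Big(\Br\big(\MC(S)^G\big)[2]\to\Br\big(\MC(S)\big)\Big).
\end{align*}
Every $\alpha\in B(S)$ is the class of a unique conic over $\MC(S)^G$ \cite{dJ}. Its pullback to $S$ is a rational threefold with a $G$-action, which we denote by $X(S,\alpha)$.

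\begin{Th}\label{main}
The subgroups of $\ON{Cr}_3$ isomorphic to $G$ are, up to conjugation, those given by the following rational threefolds:
\begin{enumerate}[(i)]
\item $\MP^3$, with the action given by an irreducible representation of $\ON{SL}_2(7)$;
\item the smooth Fano threefold $V_{22}=\ON{VSP}(f,6)$;
\item the $28$-nodal double Veronese cone $y^2=z^3-zf+h$ in $\MP(1,1,1,2_z,3_y)$;
\item the $49$-nodal sextic $Z_*\subset\MP(1,1,1,2_u,2_v)$ given by
\begin{align*}
7v^3-21u^2v-13u^3+3uf+h=0;
\end{align*}
\item the conic bundles $X(S,\alpha)$, where $S\in\{\MP^2,S_2\}$ and $\alpha\in B(S)$.
\end{enumerate}
The threefolds $X(S_2,\alpha)$ and $X(S_2,\iota\alpha)$ give the same class, and there are no other coincidences. The first four threefolds are $G$-birationally rigid.
\end{Th}

\subsection{Simple subgroups of the Cremona group}
Prokhorov found the six non-abelian finite simple groups which embed into $\ON{Cr}_3$ \cite{P12}. His proof also leads to the conjugacy classes of the three largest ones, but not to those of $G$ (see \cite[Section~1]{CS}). Cheltsov and Shramov proved the rigidity of $(i)$ and $(ii)$ and obtained three classes \cite{CS}. Ahmadinezhad added a fourth \cite{Ah}. A fifth, namely $(iii)$, is due to Abban, Cheltsov, Park, and Shramov \cite{ACPS}.

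The $G$-del Pezzo fibrations $X_n$ were studied in \cite{Ah}, \cite{Ok}, and \cite{Kr}. In the last paper, which is our starting point, Krylov proposed to classify the simple subgroups up to conjugacy and proved that $X_n$ is not rational for $n\geqslant3$. Double Veronese cones with a $G$-action are considered in \cite{P26}, and the group $\ON{PGL}_2(7)$ is treated in \cite{Fu}.

\begin{Example}
The threefold $X(S,0)$ is $S\times\MP^1$. For other examples take an involution $\sigma\in G$, write $\MC(S)=\MC(S)^\sigma(\sqrt d)$, and corestrict a symbol $(d,\varphi)$ from $\MC(S)^\sigma$ to $\MC(S)^G$. The result lies in $B(S)$. Suppose $\varphi$ has a simple zero along a curve with stabilizer $\langle\sigma\rangle$ and is a unit along the other curves of its orbit. Then the class is ramified along the image of this curve. Thus $B(S)$ is uncountable.
\end{Example}

\subsection{Rationality of the models}
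Most of the Fano threefolds which we meet have moduli, and we must decide rationality for every member. The difficult members are the singular ones. We treat them by the Noether--Fano method, by intermediate Jacobians as in \cite{Bea}, and by reduction to characteristic $3$ as in \cite{To}. In Propositions \ref{fibr} and \ref{double} we also use Shokurov's conjecture, which was proved in a recent preprint.

\begin{Th}[\cite{CKPZ}]\label{Shok}
A standard conic bundle over a rational surface $T$ with discriminant $\Delta$ is not rational if $|2K_T+\Delta|\neq\varnothing$.
\end{Th}

Section 2 collects facts about $G$. Section 3 deals with Mori fiber spaces over a base of positive dimension. In Sections 4 and 5 we reduce the remaining case to a list of Fano threefolds, using methods of \cite{Al}, \cite{P12}, and \cite{Ta}. In Sections 6 and 7 we decide their rationality and prove Theorem \ref{main}.

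\section{Preliminaries}
We work over $\MC$, except in the proof of Proposition \ref{double}. Actions are faithful and are considered up to automorphisms of $G$. We write $\equiv$ for numerical equivalence. A \emph{$G\MQ$-Fano threefold} is a terminal Fano threefold $X$ with $\ON{rk}\Cl(X)^G=1$. On such a threefold we put $A=-K_X$ and $W=H^0(X,A)$.

\begin{Def}
A rationally connected $G$-threefold is \emph{solid} if it is not $G$-birational to a $G$-Mori fiber space over a base of positive dimension.
\end{Def}

By the relative minimal model program, a solid threefold has no equivariant rational map onto a curve or a surface with uniruled fibers.

The following facts are classical, see \cite{El} and \cite{CS}.
\begin{itemize}
\item The proper subgroups of $G$ of index less than $42$ are $\mathcal S_4$, $F_{21}$, $\mathcal A_4$, $D_4$, $C_7$, $\mathcal S_3$. Their indices are $7,8,14,21,24,28$. The $21$ involutions are conjugate, and their centralizers are the groups $D_4$.
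\item The irreducible representations are $\one,V,\bar V,V_6,V_7,V_8$, where $\dim V=3$. The faithful irreducible representations of $\ON{SL}_2(7)$ have dimensions $4$, $6$, $8$. We have
\begin{gather*}
\Sym^2V=V_6,\quad \Lambda^2V=\bar V,\quad V\otimes\bar V=\one+V_8,\quad \Sym^3V=\bar V+V_7,\\
\Sym^2V_6=\one+2V_6+V_8,\quad \Sym^2V_7=\one+2V_6+V_7+V_8,\\
\Lambda^2V_7=V+\bar V+V_7+V_8 .
\end{gather*}
\item The invariants of $V$ are generated in degrees $4,6,14,21$. The curves $f=0$ and $h=0$ are smooth and meet transversally in $24$ points with stabilizer $C_7$. Orbits of points and of lines in $\MP^2$ have length at least $21$. There are unique orbits $O_{21}$ and $O_{28}$ of $21$ and $28$ points.
\item A smooth $G$-curve of genus at most $21$ has genus $3,8,10,15,17$, or $19$. In genus $3$ it is the Klein quartic. In genus $19$ the action has signature $(2,7,7)$.
\item The only log del Pezzo $G$-surfaces are $\MP^2$ and $S_2$ \cite{Bel}. Every rational $G$-surface is $G$-birational to one of them, and both are $G$-birationally superrigid. The normalizers of $G$ in their automorphism groups are $G$ and $G\times\langle\iota\rangle$ \cite{DI}.
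\end{itemize}
In suitable coordinates the Klein quartic becomes
\begin{align}\label{S4form}
\sum x_i^4+k\sum_{i<j}x_i^2x_j^2,\qquad k=\tfrac32(-1+\sqrt{-7}),
\end{align}
and one of the subgroups $\mathcal S_4$ acts by signed permutations.

\begin{Lemma}\label{49}
The function $-(f+h)$ on $(\MC^3\setminus0)/\pm1$ has exactly $49$ critical points, all nondegenerate. They lie over $O_{28}$ and $O_{21}$, with critical values $-1$ and $\frac1{27}$ respectively. Thus for $q\neq0$ the surface
\begin{align*}
\Sigma_q=\{qw^3+wf+h=0\}\subset\MP(1,1,1,2)
\end{align*}
is smooth, except that $\Sigma_{-1}$ has $28$ nodes and $\Sigma_{1/27}$ has $21$ nodes.
\end{Lemma}
\begin{proof}
By Euler's formula the scheme $df\wedge dh=0$ in $\MP^2$ misses the curve $fh=0$. Hence it is finite, of length $3^2+3\cdot5+5^2=49$. It contains $O_{21}\cup O_{28}$, because the stabilizers of these points fix no nonzero cotangent vector. So it is reduced and equals this union. Euler's formula gives the critical value $-4f^3/27h^2$, which is $-1$ at $(1:1:1)\in O_{28}$. In the coordinates \eqref{S4form} the orbits $O_{21}$ and $O_{28}$ contain $(1:0:0)$ and $(1:1:1)$. Since $h$ is a multiple of the Hessian, the values of $h^2/f^3$ at these points have ratio $k^4(1+k)/48=-27$.
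\end{proof}

\begin{Lemma}\label{fixed}
A $G$-fixed point of a threefold which is at worst compound Du Val is smooth.
\end{Lemma}
\begin{proof}
Otherwise the tangent space is $\one+V$, and the local equation is invariant. Every term of it which involves the coordinates of $V$ has order at least $4$. Such a point is not compound Du Val.
\end{proof}

Let $\Gamma$ be a moving component of the intersection of two general members of a mobile $\MQ$-Cartier system $\CM$ on a terminal threefold $X$. Subadjunction bounds its geometric genus:
\begin{align}\label{subadj}
2g(\Gamma)-2\leqslant(K_X+2\CM)\cdot\Gamma .
\end{align}

\begin{Lemma}\label{net}
A solid $G\MQ$-Fano threefold has no invariant pencil or net $\CM$ with $A-2\CM$ ample.
\end{Lemma}
\begin{proof}
We may assume that $\CM$ is mobile. The fibers of the map which it defines are uniruled, by adjunction if they are surfaces and by \eqref{subadj} if they are curves.
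\end{proof}

\begin{Lemma}\label{Gor}
Let $Y$ be a solid Fano $G$-threefold with canonical Gorenstein singularities, and let $d=-K_Y^3$. Then $|-K_Y|$ defines an embedding or a double cover. If $d\geqslant6$ and $d\neq8$, it is an embedding. If $d=8$, it is a double cover of the cone over the Veronese surface.
\end{Lemma}
\begin{proof}
By \cite{Sh} a nonempty base locus is a singular compound Du Val point, or a smooth rational curve in the smooth locus. The first case contradicts Lemma \ref{fixed}. In the second case $G$ would act faithfully on a two-dimensional normal space. So we get a projectively normal embedding or a double cover of a variety of minimal degree, see \cite[Chapter~2]{IP}.

Suppose that the image, or the intersection of the quadrics through it, is a scroll of degree at least $3$. Its ruling gives an invariant pencil of surfaces whose hyperplane sections are elliptic curves. These surfaces are uniruled, contradiction.

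It remains to exclude a complete intersection of three quadrics in $\MP^6$. The quadrics span a subrepresentation of $\Sym^2H^0(-K_Y)$ and are all irreducible. If this subrepresentation is trivial, then two independent quadrics involve only invariant coordinates. This forces $H^0(-K_Y)=\one^4+V$, and then $Y$ is a union of linear spaces. If it is not trivial, the decompositions above show that it consists of reducible quadrics or of the minors of a $2\times3$ matrix. Both cases are impossible.
\end{proof}

If a smooth threefold $X$ is rational, then its intermediate Jacobian $J(X)$ is a product of Jacobians of curves as a principally polarized abelian variety \cite{CG}. The factors are unique, so $G$ permutes them. By the Torelli theorem, if $G$ acts nontrivially on a factor $J(C)$, then it acts on $C$.

\begin{Lemma}\label{Jac}
If $H^{2,1}(X)$ is $V_6$ or $2V_6+V_8$, then $X$ is not rational.
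\end{Lemma}
\begin{proof}
Some orbit of factors would have total dimension $6$, $12$, or $20$. No index of a proper subgroup divides these numbers, and none of them is the genus of a $G$-curve.
\end{proof}

\section{Del Pezzo fibrations and conic bundles}
The generic fiber of a $G$-del Pezzo fibration over $\MP^1$ is a form of $\MP^2$ or $S_2$, twisted by the centralizer of $G$. So the fibration is $G$-birational to $\MP^2\times\MP^1$ or to
\begin{align*}
X_n:\quad a(t_0,t_1)w^2=f,
\end{align*}
where $a$ is a squarefree form of degree $2n$. Here $X_0=S_2\times\MP^1$. The threefold $X_1$ is $G$-birational to a linearized line bundle over $\MP^2$, hence to $\MP^2\times\MP^1$. For $n\geqslant3$ the threefold $X_n$ is not rational \cite{Kr}.

\begin{Lemma}\label{X2}
The threefolds $X_2$ are not rational.
\end{Lemma}
\begin{proof}
Let $E$ be the double cover of $\MP^1$ branched at $a=0$, and let $C$ be the Klein quartic. Then $X_2$ is birational to $(S_2\times E)/(\iota,-1)$. We resolve this quotient by blowing up four copies of $C$, and get a threefold $X$. The exceptional ruled surfaces give maps $j_1,\dots,j_4:H_1(C,\MZ)\to H_3(X,\MZ)$. Their images are orthogonal, and each $j_i$ multiplies the intersection form by $\pm2$. The orthogonal complement comes from $H^2(S_2)^{\iota=-1}\otimes H^1(E)$. Hence $H^{2,1}(X)=V_7+4V$.

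Suppose $X$ is rational. Eight factors of $J(X)$ cannot form an orbit, since the induced representation would contain $\one$ or $V_8$. So every orbit has total dimension $3$, $7$, $10$, or $19$. Therefore either $J(X)$ is the Jacobian of a curve of genus $19$, or $J(C)$ is an invariant factor. In the first case the translations by $E[2]$ act faithfully on the curve and commute with $G$. This is impossible for the signature $(2,7,7)$.

In the second case the inclusion of the factor is $\frac12\sum j_i\circ a_i$. Here the $a_i\in\ON{End}_GH_1(C,\MZ)$ are integers of $\MQ(\sqrt{-7})$ with $\sum|a_i|^2=2$. The image of $C\times E$ in $X$ is $C\times\MP^1$, and it meets each exceptional surface in a section. Pairing with its $3$-cycles shows that $\sum a_i$ is divisible by $2$. Thus, after renumbering, $\frac12(j_1\pm j_2)$ is integral. As $a$ varies, the monodromy permutes the $j_i$ arbitrarily, so $\frac12(j_1\pm j_3)$ is integral as well. But the pairing between these two maps is not integral.
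\end{proof}

\begin{Prop}\label{fibr}
A rational $G$-threefold which is not solid is $G$-birational to some $X(S,\alpha)$.
\end{Prop}
\begin{proof}
By the above we may assume that it is a conic bundle. The group acts faithfully on the base, which is therefore $G$-birational to $S=\MP^2$ or $S_2$. The generic fiber descends to a conic over $\MC(S)^G$, with class $\alpha$. We must show that its image $\alpha'\in\Br\MC(S)$ is zero.

Take a smooth $G$-model $T$ of $S$ on which the ramification curve $\Delta$ of $\alpha'$ has normal crossings. The pair $(T,\frac12\Delta)$ is canonical, so pseudoeffectivity of $2K_T+\Delta$ does not depend on the normal crossing model. Suppose $\alpha'\neq0$. By Theorem \ref{Shok} and \cite[Proposition~8.6]{P18} some such model is either a plane with $\deg\Delta\leqslant5$, or a ruled surface on whose fibers $\Delta$ has degree at most $3$. Hence $2K_T+\Delta$ is not pseudoeffective.

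Run the equivariant $(K_T+\frac12\Delta)$-MMP. There are no invariant rulings, so it ends with $S$, and $-(2K_S+\Delta)$ is ample. The curve $\Delta$ is invariant and nonempty. Therefore $S=\MP^2$ and $\Delta$ is the Klein quartic. The residue of $\alpha'$ is a nonzero invariant element of $H^1(\Delta,\MZ/2)$. But an element of order $7$ acts on this group with characteristic polynomial $1+t+\dots+t^6$, contradiction.
\end{proof}

We call $\alpha\in B(S)$ \emph{small} if it comes from a $G$-action on $\MP(\mathcal E)$ for a vector bundle $\mathcal E$ of rank two on $S$.

\begin{Lemma}\label{small}
If $\alpha$ and $\alpha'$ are small and $X(S,\alpha)$ is $G$-birational to $X(S',\alpha')$, then $S=S'$. Moreover $\alpha'=\alpha$, or $S=S_2$ and $\alpha'=\iota\alpha$.
\end{Lemma}
\begin{proof}
Small classes lie in the Brauer group of the stack $[S/G]$. Since $\Pic(S)^G$ is generated by a linearized bundle, there is an exact sequence (cf.\ \cite{KT})
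\begin{align*}
0\to H^2(G,\MC^*)=\{0,\beta\}\to\Br[S/G]\to H^1(G,\Pic S).
\end{align*}
The last group vanishes for $\MP^2$.

For $S_2$ we use the invariant net of quadrics in the space $\MP^3$ of Theorem \ref{main}$(i)$. Its discriminant is the Klein quartic. It gives an invariant even theta characteristic, hence an invariant root subsystem $A_7\subset E_7$. Thus $\Pic(S_2)/\MZ K=E_7^*$ has index $2$ in $A_7^*=\MZ^8/\MZ$, where $G$ permutes the basis of $\MZ^8$. As $G$ is perfect, $H^1(G,A_7^*)=0$, and $H^1(G,\Pic S_2)$ has order at most $2$. The lines on the quadrics of the net form a $\MP^1$-bundle over $S_2$. Its class $\mu$ satisfies $\mu+\iota\mu=\beta$, because a quadric is the Segre product of its two rulings and $\beta$ is the class of the ambient $\MP^3$. Hence $H^1(G,\Pic S_2)=\MZ/2$ and $\Br[S_2/G]=\{0,\beta,\mu,\iota\mu\}$.

Let $X=\MP(\mathcal E)$ and $H\subset G$. The birational invariant $H^1(H,\Pic X)$ is the quotient of $H^1(H,\Pic S)$ by the image of $\alpha$. An involution $\sigma$ fixes an elliptic curve on $S_2$, so $H^1(\langle\sigma\rangle,\Pic S_2)=(\MZ/2)^2$ by \cite{BP}. Thus $H=\langle\sigma\rangle$ distinguishes $\MP^2$ from $S_2$. Next, $H=G$ distinguishes $\{\mu,\iota\mu\}$ from $\{0,\beta\}$. Finally, $\beta$ vanishes in $\Br\MC(X)^G$ if and only if $\alpha=\beta$.
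\end{proof}

\begin{Prop}\label{conj}
The conclusion of Lemma \ref{small} holds for all $\alpha$ and $\alpha'$.
\end{Prop}
\begin{proof}
Decompose the map into $G$-equivariant Sarkisov links \cite{Co}. A link over a surface does not change the generic fiber. If all links are of this kind, we conclude by the superrigidity of $S$. There are no links from a conic bundle over a curve, since the base has no invariant ruling. So, looking at the first and the last link over a point, it is enough to prove the following: if a $G$-conic bundle $\pi:X\to T$ with class $\alpha\in B(S)$ admits such a link, then $\alpha$ is small.

In this case $T$ is a log del Pezzo surface, so $T=S$, and a multiple of $-K_X$ is mobile. Let $\Delta$ be the curve of degenerate fibers. Then $\pi_*K_X^2\equiv-(4K_S+\Delta)$ is effective. So $\deg\Delta\leqslant12$ on $\MP^2$, and $-K_S\cdot\Delta\leqslant8$ on $S_2$.

As $\pi$ has a rational section, the preimage of a component of $\Delta$ consists of two surfaces. They are swapped by $G$, because $\pi$ is extremal. Hence the stabilizer of the component has a subgroup of index $2$. The only possibility is an orbit of seven curves of degree $1$. There is no such orbit on $\MP^2$, nor on $S_2$, where invariant curves have even degree. Thus $\Delta=\varnothing$, and $X=\MP(\mathcal E)$ outside a finite subset of $S$. The bundle and the action extend over this subset.
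\end{proof}

\section{Non-Gorenstein Fano threefolds}
In this section $X$ is a solid $G\MQ$-Fano threefold.

\subsection{Singular points}
The tangent sheaf of $X$ is semistable. Indeed, its maximal destabilizing subsheaf would be an invariant foliation with rationally connected algebraic leaves \cite{KST}. The Bogomolov inequality and Reid's formula \cite{Re} give
\begin{align}\label{Bog}
0<A^3\leqslant3A\cdot c_2=72-3\sum\Big(r-\frac1r\Big),
\end{align}
where the sum is over the basket. So the basket has $N\leqslant15$ points, and the stabilizer of a non-Gorenstein point contains $\mathcal A_4$ or $F_{21}$.

\begin{Lemma}\label{points}
Every non-Gorenstein point $P$ has index $2$, and its stabilizer acts projectively irreducibly on the three odd coordinates $\xi_1,\xi_2,\xi_3$ of the index one cover. Either all these points are of type $\frac12(1,1,1)$, or $N=14$ and there are seven of them, with covers $\xi_1^2+\xi_2^2+\xi_3^2+t^2=0$.
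\end{Lemma}
\begin{proof}
Let $r$ be the index. Put $H=F_{21}$ if this group fixes $P$, and $H=\mathcal A_4$ otherwise. In the second case $r\leqslant3$ by \eqref{Bog}. A central extension $\widetilde H$ of $H$ by $\mu_r$ acts faithfully on the tangent space of the cover. It has an abelian normal subgroup of index $3$. For $H=\mathcal A_4$ and $r=2$ this holds because $-1\in\mu_2$ has determinant $-1$, so is not a commutator. Hence the tangent space has an irreducible summand of dimension $3$, on which $\mu_r$ acts by scalars. The classification of terminal points \cite{Re} now gives $r=2$.

If the cover is singular, the same classification shows that its equation contains a nonzero quadratic form in the $\xi_i$. This form is semi-invariant, hence nondegenerate, which is impossible for $F_{21}$. So the equation is $\sum\xi_i^2+t^m$, and $P$ contributes $m\geqslant2$ points to the basket. Therefore the orbit has length $7$ and $m=2$. We have $N=14$ unless there is one more, $G$-fixed, point of type $\frac12(1,1,1)$. In that case $N=15$, which is excluded in Lemma \ref{h0} and \eqref{deg} below; those arguments use only the local description just obtained.
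\end{proof}

Now $2A$ is Cartier. So $A\cdot C$, $A^2\cdot D$, and $A\cdot D^2$ lie in $\frac12\MZ$ for all curves $C$ and Weil divisors $D$. If $D$ is $\MQ$-Cartier and fails to be Cartier at $N_D$ points of the basket, then
\begin{align}\label{RR}
\chi(D)=1+\tfrac1{12}D(D+A)(2D+A)+\tfrac1{12}D\cdot c_2-\tfrac18N_D .
\end{align}
In particular,
\begin{align}\label{deg}
A^3=2\dim W-6+\tfrac N2\leqslant72-\tfrac{9N}2 .
\end{align}

\begin{Lemma}\label{mirror}
Suppose $\mathcal A_4$ fixes a non-Gorenstein point. This is so whenever $N\neq0,8$.
\begin{enumerate}[(i)]
\item An invariant member of $|A|$ has at least $21$ components. So if $W^G\neq0$, then $A^3\geqslant\frac{21}2$.
\item An irreducible three-dimensional subrepresentation of $H^0(2A)$ has at least $21$ base curves.
\end{enumerate}
\end{Lemma}
\begin{proof}
The four-group $\Pi\subset\mathcal A_4$ lifts to the commutator subgroup of $\widetilde H$. It acts on the $\xi_i$ by even sign changes and fixes $t$. An involution $\ON{diag}(1,-1,-1)$ acts on $X$ as $\ON{diag}(-1,1,1)$, so it fixes a surface pointwise. The $21$ involutions give $21$ distinct surfaces. Along each of them an involution acts on $K_X$ by $-1$. This proves $(i)$.

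The curve $\xi_2=\xi_3=0$ is fixed pointwise by $\Pi$. Exactly one involution of $G$ acts on its normal space by $-1$, so its orbit has at least $21$ elements. Along this curve $\Pi$ acts trivially on $2A$, while $V^\Pi=0$. This proves $(ii)$.
\end{proof}

\begin{Lemma}\label{index}
If $A\equiv\lambda M$ for an invariant Cartier class $M$ and $\lambda>1$, then $X$ is Gorenstein.
\end{Lemma}
\begin{proof}
We may assume that $M$ generates $\Pic(X)^G$, so that $2\lambda\in\MZ$. The equality $\chi(-M)=0$ reads
\begin{align*}
\lambda(\lambda-1)(\lambda-2)M^3=12(\lambda-2)+\tfrac32N .
\end{align*}
Suppose $N>0$. Since $M^3$ is a positive integer, \eqref{deg} leaves two cases: $\lambda=\frac32$ and $N\leqslant3$, or $\lambda=\frac52$ and $N=1$. Then $G$ has a fixed point, so $M$ is linearized. Set $B=A-\lfloor\lambda\rfloor M\equiv\frac12M$. By \eqref{RR} we have $h^0(B)=5-N$ or $3$ respectively. So $|B|$ contains an invariant pencil or net, which contradicts Lemma \ref{net}.
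\end{proof}

\begin{Lemma}[cf.\ \cite{Al}]\label{star}
Either $X$ is $G$-birational to a Gorenstein $G\MQ$-Fano threefold of Fano index at least $2$, or the following holds:
\begin{itemize}
\item[$(*)$] every subrepresentation of $W$ of dimension at least $2$ defines a mobile system $\CM$ such that the pair $(X,\CM)$ is canonical.
\end{itemize}
\end{Lemma}
\begin{proof}
Suppose $(*)$ fails for $\CM$. Take an equivariant resolution on which the mobile part $\widetilde\CM$ is free. Then $K+\widetilde\CM$ is not pseudoeffective. The equivariant $(K+\widetilde\CM)$-MMP ends with a terminal pair $(X',\CM')$, where $X'$ is a $G\MQ$-Fano threefold and $-(K_{X'}+\CM')$ is ample. By \cite[Lemma~1.22]{Al} the base points of $\CM'$ are smooth points of $X'$, so $\CM'$ is Cartier. Now apply Lemma \ref{index}.
\end{proof}

For the rest of this section we assume that \emph{no $G\MQ$-Fano model of $X$ is Gorenstein}. Then all of these models satisfy $(*)$.

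Let $Y\to X$ be the blow up of the points of type $\frac12(1,1,1)$. At a point of the other type we first make the blow up with weights $\frac12(1,1,1,2)$, and then blow up the resulting point of type $\frac12(1,1,1)$. Denote by $E_P\cong\MP^2$ the last exceptional divisor over $P$. The threefold $Y$ is Gorenstein. Put $D=-K_Y$. By $(*)$ we have $H^0(D)=W$, and by \eqref{deg} we have $D^3=2\dim W-6$.

Condition $(*)$ implies that every subrepresentation $W'\subset W$ of dimension at least $2$ contains a section with a nonzero linear term at $P$. By irreducibility,
\begin{align}\label{onto}
W'\to H^0(E_P,\mathcal O(1))\quad\text{is surjective.}
\end{align}
Thus $\dim W\neq2$. If $\dim W\geqslant3$, then $|D|$ is free near the exceptional locus. Its base curves therefore have positive degree, and $D$ is nef.

\subsection{The anticanonical system}

\begin{Lemma}\label{h0}
We have $\dim W\geqslant3$.
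\end{Lemma}
\begin{proof}
If $\dim W=1$, then $N\geqslant9$ and $A^3\leqslant\frac72$, which contradicts Lemma \ref{mirror}$(i)$. Let $W=0$. Then
\begin{align*}
13\leqslant N\leqslant15,\qquad A^3=\tfrac12(N-12),\qquad h^0(2A)=N-10 .
\end{align*}
If a Weil divisor is numerically $\lambda A$, then $\lambda A^3,\lambda^2A^3\in\frac12\MZ$, so $\lambda\in\MZ$. If $\lambda=1$, then \eqref{RR} gives $h^0\leqslant\frac N8<2$. So an invariant subsystem of $|2A|$ of dimension at least $2$ is mobile and is not composed with a pencil. Two of its members meet in a curve of degree $4A^3\leqslant6$. By Lemma \ref{mirror}$(ii)$ the representation $H^0(2A)$ is trivial.

The map given by $|2A|$ therefore factors through $X/G$. As $(2A)^3<168$, its image is a surface, of degree at least $N-12$. So a general fiber has degree at most $2$. It has at most four components, hence $G$ acts on each of them. By \eqref{subadj} they have genus at most $4$, so they are Klein quartics. The Klein quartic has no nontrivial automorphism commuting with $G$, so this family of curves is birationally trivial. Then $X$ dominates a curve of genus $3$, contradiction.
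\end{proof}

\begin{Lemma}\label{h4}
We have $\dim W=3$.
\end{Lemma}
\begin{proof}
Suppose $\dim W\geqslant4$. If $\dim W=4$, then $W^G\neq0$ and $A^3\leqslant9$, so $N=8$ and $\mathcal A_4$ fixes no non-Gorenstein point. If $\dim W\geqslant5$, then $N\leqslant13$ by \eqref{deg}. Moreover no point $P$ is $G$-fixed, as we see by applying \eqref{onto} to the kernel of the restriction to $E_P$. In both cases the non-Gorenstein points form one orbit of $N\in\{7,8\}$ quotient points.

Put $E=\sum E_P$ and $d=D^3$. Then $d$ is even and positive, $D^2E=N$, and $DE^2=-2N$. By Lemma \ref{index}, invariant Cartier classes on $X$ are numerically integer multiples of $A$. So every invariant class on $Y$ is numerically $aD-bE$ with $a,2b\in\MZ$. If $N=7$, then $b\in\MZ$, because $(E/2)^3=N/2$.

Apply Lemma \ref{Gor} to the anticanonical model of $Y$. The system $|D|$ is free and maps each $E_P$ onto a plane. Hence $d\neq8$. If $d\leqslant4$, then $W$ has just one nontrivial summand, of dimension $3$. Then all these planes coincide, although the map has degree at most $2$. Thus
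\begin{align}\label{248}
d\notin\{2,4,8\}.
\end{align}

Let $T\in|D|$ be general; it is a smooth K3 surface. We play the equivariant two-ray game on $Y$. Since $X$ is solid, it ends, possibly after a flop, with the contraction of a reduced divisor $R\equiv aD-bE$, where $a,b>0$. The flop does not affect $T$.

Suppose the contraction is crepant. Then $D^2R=0$, so $ad=bN$ and $DR^2=-bN(a+2b)$. The curve $R\vert_T$ is a reduced negative definite union of $(-2)$-curves. It has at most $19$ connected components, so $bN(a+2b)\leqslant38$. For $N=7$ the number $b$ is even, and this inequality fails. For $N=8$ we get $b\leqslant1$, so $d$ divides $8$, contrary to \eqref{248}.

Otherwise we arrive at a $G\MQ$-Fano threefold $X'$ with $h^0(-K_{X'})\geqslant4$. It has one orbit of $N'\in\{7,8\}$ points of type $\frac12(1,1,1)$. The divisors of discrepancy $\frac12$ over them must appear on our Gorenstein model. So the contraction is the blow up of these points, and $D^2R=N'$, $DR^2=-2N'$. Comparing the projections of $E\vert_T$ and $R\vert_T$ to $D^\perp$ we get
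\begin{align*}
b^2=\frac{N'(2d+N')}{N(2d+N)}.
\end{align*}
Since $2b\in\MZ$, we have $b=1$, $N'=N$, and $ad=2N$. By \eqref{248} we obtain $a=1$, so $E+R\in|D|$. For $N=7$ this contradicts Lemma \ref{mirror}$(i)$. For $N=8$ the line $\ell=E_P\cap T$ satisfies $\ell\cdot R=3$. Its stabilizer has orbits of lengths $1$ and $7$ on the components of $R$. So $\ell\cdot\ell'=3$ for some line $\ell'\subset T$. As $d=16$, this contradicts the Hodge index theorem.
\end{proof}

\subsection{The elliptic fibration}
For a binary cubic $c$ without multiple roots and a linear form $l$, possibly zero, set
\begin{align*}
Z(c,l)=\{c(w_1,w_2)+l(w_1,w_2)f+h=0\}\subset\MP(1,1,1,2,2).
\end{align*}

\begin{Prop}\label{nonGor}
A solid threefold without Gorenstein $G\MQ$-Fano models is $G$-birational to some $Z(c,l)$.
\end{Prop}
\begin{proof}
By \eqref{onto} the representation $W$ is irreducible. Since $D^3=0$ and base curves have positive degree, $|D|$ is free. It defines an elliptic fibration $Y\to\MP^2$ with disjoint sections $E_P$. The preimage of a general line is a K3 surface, so the Hodge bundle is $\mathcal O(2)$. The minimal Weierstrass equation of the Jacobian is invariant. Hence it has the form
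\begin{align}\label{Weier}
y^2=(z-e_1f)(z-e_2f)(z-e_3f)+\varepsilon h^2,\qquad e_i,\varepsilon\in\MC .
\end{align}
Its discriminant $\delta$ is a quadratic form in $f^3$ and $h^2$, so it vanishes on no line. Over the set $\delta\neq0$ the threefold $Y$ is isomorphic to \eqref{Weier}, as both are relative minimal models and smooth fibers contain no rational curves.

We claim that all sections $E_P$ are invariant. Suppose an involution $\sigma$ moves one of them. Let $\ell\subset\MP^2$ be the fixed line of $\sigma$. As $\sigma$ acts trivially on $\mathcal O(2)\vert_\ell$, it acts on the generic fiber over $\ell$ as the translation by a point of order $2$. Then $\sigma$ preserves no $E_P$. So there are eight sections, with stabilizers $F_{21}$.

The point of order $2$ is invariant under the centralizer $D_4$. The invariants of $D_4$ on $\ell$ are generated by forms $s,r$ of degrees $2,4$. Thus $h\vert_\ell=sh'$, and $f\vert_\ell$, $h'$, and the coordinate $z$ of our point are linear forms in $s^2,r$. We have $\prod(z-e_if)=-\varepsilon s^2h'^2$ on $\ell$. Since $f$ and $h$ have no common zero on $\ell$, either $\varepsilon=0$ or two of the $e_i$ coincide. In both cases $\delta$ is divisible by $f^3$ or by $h^2$. By Lemma \ref{49} it does not vanish on one of the orbits $O_{21}$, $O_{28}$. The stabilizer $D_4$ or $\mathcal S_3$ of a point of that orbit acts on the smooth fiber by translations. So its commutator subgroup acts trivially on the fiber. But this subgroup moves some of the disjoint sections, contradiction.

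Thus $X$ is $G$-birational to \eqref{Weier}. If $\varepsilon=0$, the invariant function $z/f$ has rational fibers, so $X$ is not solid. Hence we may take $\varepsilon=1$. Put $w_1=(y-h)/(z-e_1f)$ and $w_2=(y+h)/(z-e_2f)$. Then $z=w_1w_2+e_3f$, and
\begin{align*}
w_1w_2(w_2-w_1)+\big((e_3-e_2)w_2-(e_3-e_1)w_1\big)f=2h .
\end{align*}
This is an equation of the required form.
\end{proof}

\section{Gorenstein Fano threefolds}
In this section $X$ is a solid Gorenstein $G\MQ$-Fano threefold. By \cite{PII} its Picard rank is at most $4$. So $G$ acts trivially on $\Pic X$, and the rank is $1$. If the Fano index is $1$, we write $A^3=2g-2$. Then $g\leqslant10$ or $g=12$, because $X$ is smoothable \cite{Na}. We do not know that $X$ is factorial, and the next two lemmas make up for this.

\begin{Lemma}\label{BN}
If the index is $1$ and $6\leqslant g\leqslant10$, then a very general $T\in|A|$ is a Brill--Noether general K3 surface.
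\end{Lemma}
\begin{proof}
By \cite{RS} we have $\Pic T=\Cl X$. So $G$ acts on this lattice, with invariants $\MZ A$. Suppose $T$ is not Brill--Noether general. Then there is a class $M$ with $M^2=2r-2\geqslant0$, $0<e=A\cdot M\leqslant g-1$, and $(r+1)(g-e+r)>g$, see \cite[Section~2]{GLT}. Its projection $v$ to $A^\perp$ is nonzero. In our range of $g$ these inequalities give
\begin{align*}
-v^2=\frac{e^2}{2g-2}-2r+2\leqslant\frac{25}{16}.
\end{align*}
The orbit of $v$ has at least seven elements and sum zero. So it contains some $v'\neq v$ with $-(v-v')^2\leqslant\frac73\cdot\frac{25}{16}<4$. Then $v-v'$ is a $(-2)$-class orthogonal to the ample class $A$, contradiction.
\end{proof}

For $g=7,8,9,10$ let $M_g$ be the spinor tenfold, $\ON{Gr}(2,6)$, $\ON{LGr}(3,6)$, and the adjoint variety of $G_2$ respectively. We use the following results of Mukai \cite{Mu88}, \cite{Mu02}. A Brill--Noether general K3 surface of genus $g$ is a linear section of $M_g$. This embedding is unique up to $\ON{Aut}M_g$ and extends to small polarized deformations. A smooth prime Fano threefold of genus $g$ is a linear section of $M_g$; see also \cite{BKM}.

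\begin{Lemma}\label{Mukai}
If the index is $1$ and $7\leqslant g\leqslant10$, then $X$ is a linear section of $M_g$, and the action of $G$ extends to $M_g$.
\end{Lemma}
\begin{proof}
We use ribbons, as in \cite{CDS}. Let $T=\{y=0\}$ be as in Lemma \ref{BN}, and let $Q$ be the vector of its quadratic equations. The equations of $X$ are $Q+yL+y^2C$, where $L\in H^0(N_T(-1))$. Since the Clifford index is at least $3$, we have $H^0(N_T(-2))=0$ \cite{CDS}. So $L$ determines $C$.

Embed $T$ into $M_g$. For a vector $p$ of the ambient space of $M_g$, the substitution $x\mapsto x+yp$ gives equations of the same shape, with some $L=\rho(p)$. The linear map $\rho$ is injective. Indeed, if $\rho(p)=0$ and $p\neq0$, then $M_g\cap\langle T,p\rangle$ is a cone over $T$, so $\langle T,p\rangle=\MP^{g+1}$ lies in the tangent space of $M_g$ at $p$. For $g\geqslant8$ this space is too small. For $g=7$ it meets $M_7$ in codimension $3$, so the intersection could not be a threefold.

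Take a smoothing $X_t$ of $X$, with sections $T_t\subset M_g$. The images of $\rho_t$ form a vector bundle. It contains $L_t$ for $t\neq0$, hence also for $t=0$. So $L=\rho(p)$ for a unique $p$. As $X$ is not a cone, the embedding of $T$ extends uniquely to an embedding of $X$ as a linear section. Therefore this embedding is unique up to $\ON{Aut}M_g$, and the action extends.
\end{proof}

\begin{Lemma}\label{mid}
If the index is $1$ and $(*)$ holds, then $g\notin\{6,\dots,10\}$.
\end{Lemma}
\begin{proof}
Let $g=6$ or $7$. We first show that $\dim W^G\leqslant1$. Otherwise, by $(*)$, a general invariant member of $|A|$ is a Du Val K3 surface with a symplectic $G$-action. The invariant Picard rank of its minimal resolution is $1$ \cite{MuK3}. So the surface is smooth and $A$ generates its invariant Picard group. Another invariant member cuts out a reduced orbit of curves of total degree $10$ or $12$, that is, an irreducible curve. Its arithmetic genus is $g$, so its geometric genus is $3$. Then it has between one and four singular points. They are $G$-fixed, which is impossible on a smooth surface.

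Let $I_2$ be the space of quadrics through $X$; all of them are irreducible. For $g=6$ we have $W=V_8$ or $\one+V_7$. By Lemma \ref{BN} and Petri's theorem there are six quadrics and exactly five linear syzygies. So there is an invariant syzygy in $I_2\otimes W$. But an invariant element of $I_2\otimes W$ is a decomposable tensor, which is not a syzygy.

For $g=7$ the representation $I_2$ is orthogonal of dimension $10$, so $\dim I_2^G\geqslant2$. Since $\dim W=9$, this forces $W=2V+\bar V$ and $I_2=\one^2+V_8$. Then $I_2$ contains a copy of $V\otimes\bar V$, and hence reducible quadrics.

For $g=8,9,10$ the linear equations of $X$ in $M_g$ form a representation of $G$ of dimension $5,3,2$ respectively. Let $g=8$, and write $M_8=\ON{Gr}(2,U)$. Then $\Lambda^2U$ has two invariants, so $U=\one^3+V$. Thus $X$ meets the plane $\ON{Gr}(2,\one^3)$ in a fixed point, and $W$ has three summands of dimension $3$. This point is smooth, and its local ring satisfies $\mathcal O/\mathfrak m^3=\one+V+V_6$ up to duality. So a three-dimensional subrepresentation of $W$ vanishes there to order $3$, contrary to $(*)$.

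For $g=9$ the symplectic representation of dimension $6$ is $V+\bar V$. Then the linear forms on $M_9$ are $\one^2+2V_6$, with no subrepresentation of dimension $3$. For $g=10$ the group $G$ has invariants in $\mathfrak g_2$. So it centralizes a torus and lies in a Levi subgroup $\ON{GL}_2$, which is absurd.
\end{proof}

\begin{Th}\label{list}
A solid $G$-threefold is $G$-birational to some $Z(c,l)$, or to a $G\MQ$-Fano threefold from the following list:
\begin{enumerate}[(a)]
\item $\MP^3$ or $V_{22}$, as in Theorem \ref{main};
\item a smooth quartic double solid or a smooth quartic threefold;
\item a double Veronese cone $y^2=z^3+azf+h$;
\item a sextic double solid $y^2=t^6+at^2f+h$;
\item an intersection of an invariant quadric and an invariant cubic in $\MP(V_6)$.
\end{enumerate}
\end{Th}
\begin{proof}
By Proposition \ref{nonGor} and Lemma \ref{star} we may assume that $X$ is Gorenstein, and that its index is at least $2$ or $(*)$ holds.

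The action on $\MP(\one+V)$ is not solid. Quadrics and cubics in $\MP^4=\MP(\one^2+V)$ are reducible if they are invariant. An invariant intersection of two quadrics in $\MP^5$ is a cone. A del Pezzo threefold of degree $5$ with $\ON{rk}\Cl^G=1$ is smooth \cite{PI}, so its automorphism group is $\ON{PGL}_2$. In degree $2$ the branch surface is $t^4+f=0$, or the unique invariant quartic of the irreducible action, which is smooth \cite{CS}. Degree $1$ gives $(c)$; the coefficient of $h$ is nonzero because the singularities are isolated.

Let the index be $1$. We use Lemmas \ref{fixed} and \ref{Gor}. Genus $2$ gives $(d)$. Genus $3$ gives a smooth quartic $a(t_0,t_1)+f=0$. Genus $4$ gives $(e)$: there are no invariant cubics on $V+\bar V$, no invariant quadrics on $2V$, and only cones on $\one^3+V$. In genus $5$ the index would be $2$. Lemma \ref{mid} excludes $6\leqslant g\leqslant10$.

If $g=12$, then $X$ has at most one singular point \cite{P16}, so it is smooth. It is defined by a canonical net of skew forms of rank $6$ on a space $U$ of dimension $7$ \cite{Mu02}, \cite{BKM}. The seven cubic Pfaffians of the net have no common zero, so they are linearly independent by the Buchsbaum--Eisenbud theorem. As $\Sym^3V=\bar V+V_7$, we get $U=V_7$. Each of $V$ and $\bar V$ occurs once in $\Lambda^2V_7$, so $X$ is unique.
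\end{proof}

\section{Sextics in $\MP(1,1,1,2,2)$}
Let $Z=Z(c,l)$. We have $A=\mathcal O(1)$ and $A^3=\frac32$, and there are three points of type $\frac12(1,1,1)$. If $l=0$, then $Z$ is quasi-smooth and $\Cl Z=\MZ$. If $l\neq0$, we take $l=w_1$ and put $\gamma(\tau)=c(1,\tau)$. This polynomial has simple roots and degree $2$ or $3$. All other singular points lie in the chart
\begin{align*}
Z^\circ=\{w_1\neq0\}=\{\gamma(\tau)+f+h=0\}/\pm1 .
\end{align*}
By Lemma \ref{49} they are of type $A_1$ or $A_2$, and $h\neq0$ at each of them. Up to an affine substitution there is one cubic $\gamma$ with critical values $-1$ and $\frac1{27}$. It defines $Z_*$.

\begin{Lemma}\label{fact}
If $Z\neq Z_*$, then $\ON{rk}\Cl Z=1$. In all cases $\ON{rk}\Cl(Z)^G=1$.
\end{Lemma}
\begin{proof}
The quotient $Z/G$ is a hypersurface in $\MP(4,6,14,2,2)$ whose equation is linear in $h$. So it is a weighted projective space, which proves the second claim.

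The complement of $Z^\circ$ is irreducible, and the fibers of $\tau:Z^\circ\to\mathbb A^1$ are integral. So $\ON{rk}\Cl Z$ is the Picard rank of $\Sigma_q$ over $\MC(\tau)$, where $q=\gamma(\tau)$. Over $\MC(q)$ this rank is $1$, by the same argument for $\MC^3/\pm1$. Let $L/\MC(q)$ be the splitting field of the Picard group. It is unramified outside $0,-1,\frac1{27},\infty$. Over $-1$ and $\frac1{27}$ the inertia has order at most $2$, since the degenerations are nodal. Over $\infty$ its order divides $3$, since rescaling $w$ by $q^{-1/3}$ gives a smooth limit.

If the rank over $\MC(\tau)$ is greater than $1$, then $\MC(\tau)\subset L$, because $\deg\gamma$ is prime. Looking at $\infty$ we get $\deg\gamma=3$. As $0$ is not a critical value of $\gamma$, its critical values are $-1$ and $\frac1{27}$.
\end{proof}

\begin{Prop}\label{rigid}
Every $Z$ is $G$-birationally rigid. If $Z\neq Z_*$, then $Z$ is birationally rigid, and in particular it is not rational.
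\end{Prop}
\begin{proof}
We follow \cite{CPR}. Let $\CM\equiv nA$ be a mobile system, invariant in the equivariant case. By the Noether--Fano inequality it is enough to make the pair $(Z,\frac1n\CM)$ canonical by equivariant birational self-maps. Let $D_1,D_2\in\CM$ be general.

\emph{Quotient points.} We may assume that the point is $x=w_1=0$ and that the equation is
\begin{align*}
w_1w_2^2+(w_1^2+bf)w_2+b'w_1f+h=0 .
\end{align*}
After blowing up the point, the anticanonical class defines a morphism of degree $2$ onto $\MP(1,1,1,2)$. It contracts the curves $w_1=bf=h=0$. If $b=0$, these curves sweep out a divisor, so the point is not a non-canonical center. If $b\neq0$, there are finitely many of them. The Galois involution is then a Sarkisov link, and it decreases $n$ whenever the point is a center. So we may assume that the pair is canonical at the quotient points. By \cite{Ka} it is then canonical along all curves through them.

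\emph{Smooth points.} The system $|2A|$ is very ample, so $\mult_PD_1\cdot D_2\leqslant3n^2$. At a center this multiplicity would exceed $4n^2$.

\emph{Points of type $A_1$ and $A_2$.} At a center $P$ of type $cA_1$ we have $\mult_PD_1\cdot D_2>2n^2$ by \cite{KOPP}. Let $\Gamma$ be the fiber through $P$ of the projection to $\MP^2$. It is a plane cubic with $A\cdot\Gamma=\frac32$. It is irreducible because $h(P)\neq0$, so $\mult_P\Gamma\leqslant2$. Write $D_1\cdot D_2=m\Gamma+\Gamma'$; then $m\leqslant n^2$. Intersecting $\Gamma'$ with a general member of $|A|$ through $P$ we get
\begin{align*}
\mult_PD_1\cdot D_2\leqslant2m+\tfrac32(n^2-m)\leqslant2n^2 .
\end{align*}

\emph{Curves.} A center $C$ satisfies $A\cdot C<\frac32$, so $A\cdot C=1$. Thus $C$ is a section of the projection over a line. The derivatives of the equation with respect to $w_1,w_2$ restrict to binary quartics on $C$. They are not both zero, since the discriminant of the projection is a form in $f^3,h^2$ and vanishes on no line. So $C$ contains $m\leqslant4$ singular points of $Z$.

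Let $T\in|2A|$ be a general surface containing $C$. It has nodes at these $m$ points and is smooth elsewhere. Here we use that a smooth curve through an $A_2$-point is not tangent to the singular line of the tangent cone. As $K_T=A\vert_T$, we get $C^2=-3+\frac m2\leqslant-1$. Write $\frac1n\CM\vert_T=\lambda C+\mathcal L$, where $\mathcal L$ is mobile and $\lambda>1$. Then $\mathcal L^2\leqslant3-2\lambda-\lambda^2<0$, contradiction.
\end{proof}

\begin{Prop}\label{rat}
The threefold $Z_*$ is rational.
\end{Prop}
\begin{proof}
By Proposition \ref{rigid} it is enough to find one rational threefold $Z(c,l)$. In the coordinates \eqref{S4form} put $s=x_0^2+x_1^2$, $t=x_2^2$, and $r=x_0^2x_1^2$. These forms are invariant under a subgroup $D_4$. Both $f$ and $h$ are polynomials in $s,t,r$ which are linear in $r$, and in $f$ the coefficient of $r$ is a nonzero constant. Eliminating $r$ we get an identity
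\begin{align*}
c(s,t)+l(s,t)f+h=0 .
\end{align*}
The cubic $c$ has no multiple roots, since $h$ cuts out a reduced divisor on the Klein quartic. The threefold $Z=Z(c,l)$ contains the plane $\Pi=\{w_1=s,\ w_2=t\}$.

Project from $\Pi$: substitute $w_1=s+u$, $w_2=t+\tau u$, and divide by $u$. We obtain a quartic $F\subset\MP(1,1,1,2_u)$ over $\MC(\tau)$, with leading term $c(1,\tau)u^2$. The blow up of $\Pi$ has isolated singularities, because the equation of $Z$ has a quadratic part of rank at least $3$ at each Gorenstein singular point. Hence $F$ is a smooth del Pezzo surface of degree $2$.

The group $D_4$ lies in two maximal subgroups of $G$, which together contain $13$ involutions. Let $\sigma$ be one of the other eight. Then $\sigma$ and $D_4$ generate $G$, so $\sigma$ fixes no nonzero form in $\langle s,t\rangle$. Therefore
\begin{align*}
\sigma s-s=m\lambda_1,\qquad\sigma t-t=m\lambda_2 .
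\end{align*}
Here $m=0$ is the fixed line of $\sigma$, and $\lambda_1,\lambda_2$ are independent linear forms vanishing at its isolated fixed point. The plane $\sigma\Pi$ cuts out on $F$ a $(-1)$-curve lying over the line $\lambda_2=\tau\lambda_1$. These eight lines are distinct. So $F$ has eight pairs of $(-1)$-curves, each curve being defined over $\MC(\tau)$.

Contract one of them. We get a smooth cubic surface with at least seven lines over $\MC(\tau)$. Two of these lines are skew, so the surface is rational over $\MC(\tau)$.
\end{proof}

\section{The remaining families}

\subsection{Double covers}
\begin{Prop}\label{double}
The only rational threefold in the families $(c)$ and $(d)$ is the double Veronese cone with $a^3=-1$.
\end{Prop}
\begin{proof}
The smooth members are not rational, see \cite{Gr} and \cite[Chapter~9]{IP}. By Lemma \ref{49} we may assume that $a=3$ or $a=-1$.

Let $a=3$. Modulo $3$ our threefolds become $y^2=z^3+h$ and $y^2=t^6+h$. We find the critical points of $h$ in characteristic $3$. None of them lies on a coordinate line. Divide the monomials $x_0x_1^5$, $x_1x_2^5$, $x_2x_0^5$ by $x_0^2x_1^2x_2^2$. At a critical point the quotients are $\theta,\theta+1,\theta-1$, where $\theta^3-\theta=1$. So there are $21$ critical points, all nondegenerate and with $h\neq0$. Hence both reductions have only $A_2$-points. One blow up resolves such a point, and its exceptional divisor is a quadric cone. So the resolution is universally $\ON{CH}_0$-trivial.

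In the chart $x_0=1$ consider the form $\omega=dx_1\wedge dx_2/y$. It has the same shape in the other two charts. It is regular on the smooth locus, since $2y\,dy=dh$. It is also regular on the blow ups, where $dx_1\wedge dx_2$ vanishes along the exceptional divisor and $y$ vanishes to order one. By \cite[Lemma~2.2]{To} the resolutions are not universally $\ON{CH}_0$-trivial varieties. The specialization theorem \cite[Th\'eor\`eme~1.14]{CTP} shows that the complex threefolds are not stably rational.

Let $a=-1$. The double Veronese cone $Y$ has $28$ nodes. So it is the anticanonical model of $\MP^3$ blown up at seven points \cite{ACPS}. In particular it is rational and $\ON{rk}\Cl Y=8$.

Let $X$ be the sextic double solid. The sign changes of $y$ and $t$ give three involutions of $X$. The quotients are $\MP^3$, $Y$, and the threefold $Y'$ given by $u^2=z(z^3-zf+h)$. The substitution $u=z(w+z)$ identifies $Y'$, outside the irreducible divisors $z=0$, with $zw(w+2z)+zf=h$. This is a threefold $Z(c,l)$ with $\deg\gamma=2$. By Lemma \ref{fact} we get $\ON{rk}\Cl Y'=1$, and hence $\ON{rk}\Cl X=8$.

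Project from one of the seven points, and flop the lines joining it to the other six. This gives a small resolution of $Y$ which is a $\MP^1$-bundle over a surface $T$ of Picard rank $7$. The cover $X\to Y$ is branched along the smooth anticanonical K3 surface $z=0$, which misses the nodes. So the induced small resolution of $X$ is a conic bundle over $T$. It is standard, because its Picard rank is $8$. Its discriminant is the branch curve of the map from the K3 surface to $T$, and so lies in $|-2K_T|$. By Theorem \ref{Shok} the threefold $X$ is not rational.
\end{proof}

\subsection{Intersections of a quadric and a cubic}
\begin{Prop}\label{23}
A $G\MQ$-Fano threefold $X$ in the family $(e)$ is not rational.
\end{Prop}
\begin{proof}
Realize $V_6$ as the hyperplane $\sum y_i=0$ in a permutation representation $\MC^7$. The quadric is $Q=\{\sum y_i^2=0\}$. The invariant cubics form a pencil, and the member $\sum y_i^3=0$ cuts out a smooth threefold \cite{Bea}. For a smooth member $X_t$ we have
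\begin{align*}
H^{2,1}(X_t)=H^0(Q,\mathcal O(2))=2V_6+V_8 ,
\end{align*}
so Lemma \ref{Jac} applies.

Suppose $X$ is singular, and denote the Milnor fibers by $F_P$. There is an equivariant exact sequence in rational cohomology
\begin{align}\label{van}
0\to H^3(X)\to H^3(X_t)\to\bigoplus H^3(F_P)\to H^4(X)\to H^4(X_t)\to0,
\end{align}
and $H^4(X)$ is dual to $\Cl(X)_\MQ$. By \cite{Na} there are at most $39$ singular points. So a singular point $P$ is fixed by $C_7$, $D_4$, $\mathcal S_3$, or $\mathcal A_4$.

The fixed points of $C_7$ lie on the Veronese surfaces given by $V_6=\Sym^2V$ and $V_6=\Sym^2\bar V$. At most one member of the pencil is singular at $P$. So $X$ is cut out by the corresponding determinantal cubic. Then $X$ is singular along a curve, contradiction.

Let $P$ be fixed by $D_4$ or $\mathcal S_3$. The nontrivial characters of these groups are real and occur at most once in $V_6$. So their eigenvectors do not lie on $Q$, and $P$ is given by an invariant vector. Then the local equation of $X$ is invariant, and the group acts on $T_PQ$ with determinant $1$. The representation $H^3(F_P)$ is the Milnor algebra twisted by this determinant, so it has a nonzero invariant. Since $H^3(X_t)^G=0$, the sequence \eqref{van} gives $\ON{rk}\Cl(X)^G\geqslant2$, contradiction.

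Finally, $V_6\vert_{\mathcal A_4}=\one+\chi+\bar\chi+U$, where $U$ is irreducible of dimension $3$. The points $\chi$ and $\bar\chi$ lie on $Q$ and are swapped by $\mathcal S_4$. We may take $P=\chi$. Then $T_PQ=\bar\chi+U$, and the local equation is invariant. Its quadratic part is nonzero, so it is a nondegenerate form on $U$. The remaining direction is that of the conic $Q\cap\MP(\one+\chi+\bar\chi)$, which is fixed by the four-group. The cubic has degree $6$ on this conic, and does not vanish identically since $P$ is isolated. So it vanishes to order exactly $3$ at both points, and $P$ is of type $A_2$.

Thus $X$ is a rational homology manifold, and by \eqref{van} each orbit of $14$ singular points decreases $b_3=40$ by $28$. So there is one orbit, and a resolution of $X$ has $H^{2,1}=V_6$. We apply Lemma \ref{Jac} again.
\end{proof}

\subsection{Epilogue}
\begin{proof}[Proof of Theorem \ref{main}]
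Let $X$ be a rational $G$-threefold. If it is not solid, it is $G$-birational to some $X(S,\alpha)$ by Proposition \ref{fibr}. Otherwise we apply Theorem \ref{list}. The threefolds in $(b)$ are not rational \cite[Chapters~8--9]{IP}. Propositions \ref{rigid}, \ref{double}, and \ref{23} then leave only the threefolds $(i)$--$(iv)$.

The first two of these are rational and $G$-birationally rigid by \cite{CS}, the third by \cite{ACPS}, and the fourth by Propositions \ref{rigid} and \ref{rat}. They are pairwise non-isomorphic. So they give four distinct conjugacy classes, none of which occurs in $(v)$. The coincidences within $(v)$ are described by Proposition \ref{conj}.
\end{proof}

\end{document}
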